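\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{assume}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Decoding arbitrary algebraic geometry codes in almost quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic geometry code of length $N$ on any smooth projective curve of genus $g$ over a field with $q$ elements. We prove that, after a polynomial time precomputation, it can be decoded up to half its designed distance by a Las Vegas algorithm using $(N+g)^{2+o(1)}\log^3q$ bit operations. The same bound holds for list decoding to within $\epsilon(N+g)$ of the Johnson radius. The best earlier exponent for general curves was that of matrix multiplication. In fixed characteristic, we also show that every fixed pattern of fewer erasures than the designed distance is corrected by a linear circuit of size $(N+g)^{1+o(1)}$.
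\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $k$ be a field of characteristic $p$ with $q$ elements, and let $X$ be a curve of genus $g$ over $k$. All our curves are smooth, projective and geometrically irreducible. Let $D=P_1+\cdots+P_N$ be a sum of distinct rational points, and let $G$ be a divisor disjoint from $D$ with $0\le\deg G<N$. We write $L(G)=\HH^0(X,\OO_X(G))$ and $n=N+g$. The algebraic geometry code attached to these data is
$$C(D,G)=\{(f(P_1),\dots,f(P_N)) : f\in L(G)\}.$$
Its minimum distance is at least the designed distance $d^*=N-\deg G$. Non-zero residue codes of positive designed distance also have this form \cite[\S2.2]{St}. Since the work of Feng and Rao \cite{FR} and of Ehrhard \cite{Eh}, it has been known how to correct $\lfloor(d^*-1)/2\rfloor$ errors in cubic time. A problem going back to the surveys \cite{HP,HLP} asks whether this can be done in quadratic time for all algebraic geometry codes.

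Faster decoders are known when $X$ has special features; see \cite{Sa,Ko,NW,BRS,BN,LD}. Most of them need a rational function of small degree $\mu$ on $X$. Counting points in its fibers gives $N\le\mu(q+1)$. Hence long codes over a fixed field have no such function.

Two lines of work are closest to ours. Beelen, Rosenkilde and Solomatov \cite{BRS}, and then Beelen and Neiger \cite{BN}, treat arbitrary curves. For fixed list size their algorithms use about $\mu^{\omega-1}n$ operations, where $\omega$ is the exponent of matrix multiplication. For asymptotically good families of curves over a fixed field this is about $N^\omega$. Narayanan and Weidner \cite{NW} construct special subcodes on the Garcia--Stichtenoth tower that can be encoded quickly, and they decode these with Wiedemann's algorithm. They get close to half the designed distance with exponent $2+(\omega-2)/\kappa$, where their gap to the Singleton bound grows linearly with the integer $\kappa\ge2$. Faster encoders on the Garcia--Stichtenoth towers are given in \cite{TF}.

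We show that the exponent $2$ can be approached on every curve and over every finite field, with no loss in rate or in decoding radius.

\begin{theorem}
\label{thm:unique}
For each $\delta>0$ there is a Las Vegas algorithm with the following property. For every triple $(X,D,G)$ there is a table of $O(n^{2+\delta})$ elements of $k$ such that, given the table and a word at distance at most $(d^*-1)/2$ from $C(D,G)$, the algorithm finds the nearest codeword in an expected number of $O(n^{2+\delta}\log^3q)$ bit operations.
\end{theorem}

The table is computed once for each code, in expected polynomial time (see Remark \ref{rem:pre}). Theorem \ref{thm:unique} answers the question above as far as the exponent is concerned. We do not obtain the literal bound $O(N^2)$, and we do not obtain a deterministic algorithm.

\begin{theorem}
\label{thm:list}
Fix $\epsilon>0$. With the bounds of Theorem $\ref{thm:unique}$, and constants depending on $\epsilon$, one can list all codewords of $C(D,G)$ within distance $N-\sqrt{N\deg G}-\epsilon n$ of a given word.
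\end{theorem}

Let $A(q)$ be the limit superior of $\#X(k)/g$ over all curves $X$ over $k$ as $g\to\infty$.

\begin{corollary}
\label{cor:good}
Fix $q$, $\delta>0$ and $0<R<1-1/A(q)$. There are codes over $k$ of length $N\to\infty$ and rate at least $R$, with $d^*/N\to1-R-1/A(q)$, that are decoded up to half the designed distance in expected time $O(N^{2+\delta})$ once their tables are given. They can be taken on any sequence of curves attaining $A(q)$.
\end{corollary}

For $q=p^2$ this applies to the original codes of Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ} on classical modular curves.

In fixed characteristic, the problems that are linear in the received word admit almost linear solutions. A linear circuit over $k$ is built from additions and multiplications by constants, and its size is the number of gates.

\begin{theorem}
\label{thm:erasure}
Fix $p$ and $\delta>0$. Let $I$ and $Y$ be disjoint sets of rational points of $X$, viewed as divisors, and let $G$ be a divisor disjoint from both. Here put $n=g+|\deg G|+\#I+\#Y$.
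\begin{itemize}
\item[(i)] If $\#I>\deg G$, there is a linear circuit of size $O(n^{1+\delta})$ that takes $f|_I$ to $f|_Y$ for all $f\in L(G)$.
\item[(ii)] If $\deg(G-Y)>2g-2$, then $L(G)\to k^Y$ has a linear right inverse $\sigma$ such that $a\mapsto\sigma(a)|_I$ is computed by a linear circuit of size $O(n^{1+\delta})$.
\end{itemize}
\end{theorem}

Part (i) corrects any pattern of at most $d^*-1$ erasures. The circuit depends on the pattern.

All these statements reduce to the case of a large constant field. Indeed, let $k'/k$ be an extension of degree $O(\log n)$. The code $C(D,G)$ consists of the $k$-rational words of the corresponding code over $k'$, which has the same designed distance. A linear circuit over $k'$ is simulated over $k$ with an overhead of $O(\log^2n)$, and we may apply a $k$-linear retraction $k'\to k$ to its outputs. We therefore work from now on in the following setting.

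\begin{assume}
\label{ass:main}
The integer $n\ge g$ is sufficiently large, and $q\ge n^6$. By Weil's bound, $X$ then has at least $q/2$ rational points.
\end{assume}

\begin{nota}
\label{not:main}
Fix a large integer $\nu$.
\begin{enumerate}
\item[(a)] A quantity is \emph{small} if it is $O(n^{c/\nu})$, and \emph{moderate} if it is $O(n^{1+c/\nu})$. Here $c$ is independent of $\nu$, while the implied constant may depend on $\nu$. A divisor is moderate if the absolute value of its degree is. Only finitely many values of $c$ occur in our proofs. So for $\nu$ large in terms of $\delta$, all small quantities are $O(n^\delta)$ and all moderate quantities are at most $n^2$.
\item[(b)]  For an invertible sheaf $\mathcal{L}$ and an effective divisor $T=\sum a_PP$, put $\mathcal{L}|_T=\mathcal{L}/\mathcal{L}(-T)$ and $\OO_T=\OO_X|_T$. There are at least $q/d$ monic irreducible polynomials of each degree $d$. If $\deg T\le q$, we can therefore attach distinct such polynomials $h_P$ of degree $\deg P$ to the places of $T$. Then $\OO_T\cong k[z]/(\prod h_P^{a_P})$. By \emph{coordinates} on $\mathcal{L}|_T$ we mean those given by the powers of a generator $z$ of the algebra $\OO_T$ and by a generator of the module $\mathcal{L}|_T$.
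\item[(c)] We denote by $\mathcal{P}_m$ the space of polynomials over $k$ in $\nu$ variables that have degree less than $m$ in each variable.
\end{enumerate}
\end{nota}

Theorems \ref{thm:unique} and \ref{thm:list} are deduced from the following result on linear systems in Riemann--Roch spaces.

\begin{theorem}
\label{thm:solver}
Suppose Assumption $\ref{ass:main}$ holds, and fix $r,s\ge1$ and $\delta>0$. Let $F_1,\dots,F_r$ be divisors with $|\deg F_j|=O(n)$. Let $\mathcal{T}$ be a set of $O(n^2)$ rational points outside their supports, each with a chosen uniformizer. Then there is a table of $O(n^{2+\delta})$ elements of $k$ with which a randomized algorithm performs the following task in $O(n^{2+\delta}\log^2q)$ bit operations.
\begin{itemize}
\item The input is a subset $\mathcal{S}\subset\mathcal{T}$ of size $O(n)$, and $O(n)$ homogeneous linear equations in an unknown $(f_1,\dots,f_r)\in\prod_jL(F_j)$. Each equation involves only the first $s$ Taylor coefficients of the $f_j$ at a single point of $\mathcal{S}$.
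\item The output consists of the first $s$ Taylor coefficients of a solution at all points of $\mathcal{S}$. If there is a non-zero solution, the solution returned is non-zero with probability at least $1/2$.
\end{itemize}
\end{theorem}

The use of Wiedemann's algorithm in this context is taken from \cite{NW}. Our argument departs from theirs at two points.
\begin{enumerate}
\item[(A)] In \cite{NW}, functions that can be evaluated quickly come from the recursion defining the tower. We produce them on any curve by lifting the inverse Kronecker substitution of Umans and Kedlaya--Umans \cite{Um,KU} from a finite subscheme. The space obtained fills only a vanishing fraction of the Riemann--Roch space containing it.
\item[(B)] We show that the sum of a small number of random multiples of this space contains a \emph{complete} Riemann--Roch space. The unwanted poles are then removed by adding equations, so that nothing is lost in the parameters of the code.
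\end{enumerate}

Theorem \ref{thm:solver} is proved in \S\ref{s:solver}, and the decoding algorithms are derived from it in \S\ref{s:decode}. In \S\ref{s:erasure} we combine construction (A) with the Cartier operator to prove Theorem \ref{thm:erasure}.

\section{Proof of Theorem \ref{thm:solver}}
\label{s:solver}

We use without comment that multiplication, division, multipoint evaluation, interpolation and Chinese remaindering of polynomials in one variable have quasi-linear cost \cite{GG}. We also need two published results.
\begin{enumerate}
\item[(KU)] Fix $\nu$ and $\eta>0$. An element of $\mathcal{P}_m$ can be evaluated at $M$ points of $k^\nu$ in $O((m^\nu+M)^{1+\eta}\log^2q)$ bit operations \cite[\S4]{KU}.
\item[(W)] Suppose $M$ is large and $q\ge M^3$. Given an $M\times M$ matrix over $k$, there is a randomized algorithm that uses $O(M)$ products of the matrix with vectors and $M^2(\log M)^{O(1)}$ further field operations. Outside an event of probability at most $1/10$, it returns a uniformly distributed vector in the kernel \cite{Wi,KS}.
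\end{enumerate}
We take $\eta=1/\nu$. A computation has \emph{moderate cost} if its number of bit operations is a moderate multiple of $\log^2q$. The first lemma is the reduction used in \cite{Um,KU}.

\begin{lemma}
\label{lem:comp}
Let $h\in k[z]$ and $\xi_1,\dots,\xi_\nu\in k[z]/(h)$, and suppose $\deg h$ and $m^\nu$ are moderate. Then the map $\mathcal{P}_m\to k[z]/(h)$ given by $\phi\mapsto\phi(\xi_1,\dots,\xi_\nu)$ has moderate cost.
\end{lemma}

\begin{proof}
Represent the $\xi_i$ by polynomials of degree less than $\deg h$. Then $\phi(\xi_1(z),\dots,\xi_\nu(z))$ has degree less than $\nu m\deg h$, which is moderate because $m$ is small. Evaluate it at this many elements of $k$ by (KU), interpolate, and reduce modulo $h$.
\end{proof}

\begin{lemma}
\label{lem:lift}
Let $Y\neq0$ be a moderate effective divisor, and let $Q$ be a rational point outside $Y$. Put $m=\lceil(\deg Y)^{1/\nu}\rceil$ and $B=\nu m(\deg Y+2g)Q$. Then $L(B)\to\OO_Y$ has a linear right inverse $w$ such that, for every moderate effective divisor $T$, the map $a\mapsto w(a)|_T\in\OO_X(B)|_T$ has moderate cost.
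\end{lemma}

\begin{proof}
Let $B_0=(\deg Y+2g)Q$, and let $z$ be the chosen generator of $\OO_Y$. Since $\deg(B_0-Y-Q)=2g-1$, the map $L(B_0)\to\OO_X(B_0)|_{Y+Q}$ is surjective. So there are functions $x_1,\dots,x_\nu$ with polar divisor exactly $B_0$ such that $x_i|_Y=z^{m^{i-1}}$. For $0\le e<\deg Y$, write $e=\sum_ie_im^{i-1}$ in base $m$, and define
$$w(z^e)=x_1^{e_1}\cdots x_\nu^{e_\nu}.$$
This is a right inverse. Moreover, $w(a)=\phi(x_1,\dots,x_\nu)$, where the coefficients of $\phi\in\mathcal{P}_m$ are the coordinates of $a$.

Given $T$, choose $c_i\in k$ that is not a value of $x_i$ at a place of $T$. Then $\xi_i=1/(x_i-c_i)$ is regular along $T$, and
$$\phi(x_1,\dots,x_\nu)=\widetilde\phi(\xi_1,\dots,\xi_\nu)\prod_i(x_i-c_i)^{m-1}$$
for some $\widetilde\phi\in\mathcal{P}_m$. We obtain $\widetilde\phi$ from $\phi$ by applying a fixed $m\times m$ matrix in each variable, which takes $O(m^{\nu+1})$ operations. Now apply Lemma \ref{lem:comp} in $\OO_T$, and multiply by the fixed section $\prod_i(x_i-c_i)^{m-1}$ of $\OO_X(B)$.
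\end{proof}

For the rest of this section, fix $Y$ of degree $n$, and let $B$ and $w$ be as in Lemma \ref{lem:lift}. Put $W=w(\OO_Y)$ and $b=\deg B$. Then $\dim W=n$, the number $b$ is moderate, and $b\ge n^{1+1/\nu}>2g$. The integer $J=\lceil(4b+2)/n\rceil$ is small.

\begin{proposition}
\label{prop:span}
Choose $\beta_1,\dots,\beta_J\in L(3B)$ independently and uniformly at random, and let $V=\beta_1W+\cdots+\beta_JW$. With probability at least $1-1/q$, there is an effective divisor $Z$ of degree at most $b$ such that
$$L(4B-Z)\subset V\subset L(4B).$$
\end{proposition}

\begin{proof}
For an effective divisor $Z$, let $\langle Z\rangle\subset L(4B)^*$ be the annihilator of $L(4B-Z)$. Call $\lambda\in L(4B)^*$ \emph{sparse} if $\lambda\in\langle Z\rangle$ for some effective $Z$ of degree at most $b$.

If $0\ne f\in W$, then $f\,L(3B)=L(4B-Z_f)$, where $Z_f=B+\mathrm{div}(f)$ is effective of degree $b$. So if $\lambda$ is not sparse, no non-zero $f\in W$ satisfies $\lambda(f\,L(3B))=0$. Equivalently, the map
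$$L(3B)\to W^*,\qquad \beta\mapsto(f\mapsto\lambda(\beta f))$$
is surjective. Such a $\lambda$ therefore annihilates $V$ with probability $q^{-nJ}\le q^{-4b-2}$. There are at most $q^{4b+1}$ functionals. Hence, with probability at least $1-1/q$, the annihilator $U$ of $V$ consists of sparse functionals. Assume this from now on. We must show that one divisor $Z$ serves for all of $U$.

Write $\vee$ and $\wedge$ for the maximum and minimum of divisors. If $Z,Z'$ are effective and $\deg(Z\vee Z')\le3b$, then $\deg(4B-Z\vee Z')>2g$. Comparing dimensions by Riemann--Roch gives $L(4B-Z)+L(4B-Z')=L(4B-Z\wedge Z')$, that is,
\begin{equation}
\label{eq:meet}
\langle Z\rangle\cap\langle Z'\rangle=\langle Z\wedge Z'\rangle.
\end{equation}
For sparse $\lambda$, let $Z(\lambda)$ be an effective divisor of least degree with $\lambda\in\langle Z(\lambda)\rangle$. By Equation (\ref{eq:meet}), if $Z'$ is effective of degree at most $2b$, then
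\begin{equation}
\label{eq:least}
\lambda\in\langle Z'\rangle\quad\Longleftrightarrow\quad Z(\lambda)\le Z'.
\end{equation}

Choose $\lambda_0\in U$ so that $Z=Z(\lambda_0)$ has maximal degree. Let $\lambda\in U$, and put $Z'=Z\vee Z(\lambda)$. For each place $P$ of $Z'$, Equation (\ref{eq:least}) shows that $\lambda_0$ and $\lambda$ do not both lie in $\langle Z'-P\rangle$. So $\lambda_0+c\lambda\in\langle Z'-P\rangle$ for at most one $c\in k$. As $q>2b$, some $c$ avoids this for all $P$. The sparse functional $\lambda_0+c\lambda$ lies in $\langle Z'\rangle$, and hence $Z(\lambda_0+c\lambda)=Z'$. Maximality forces $Z'=Z$. Thus $U\subset\langle Z\rangle$, which means $L(4B-Z)\subset V$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:solver}$]
Fix $V$ and $Z$ as in Proposition \ref{prop:span}. Since $n$ is large, $\deg(4B-Z-F_j)\ge g$. Choose $0\ne\varphi_j\in L(4B-Z-F_j)$, and put $Y_j=4B-F_j+\mathrm{div}(\varphi_j)$. This is a moderate divisor with $Y_j\ge Z$. Therefore
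\begin{equation}
\label{eq:exact}
\varphi_jL(F_j)=L(4B-Y_j)=\{v\in V: v|_{Y_j}=0\},
\end{equation}
where $v$ is viewed as a section of $\OO_X(4B)$.

Take $a_{ij}\in\OO_Y$ as unknowns, for $1\le i\le J$ and $1\le j\le r$, and put $v_j=\sum_i\beta_iw(a_{ij})$. Impose the equations $v_j|_{Y_j}=0$, together with the input equations for $f_j=v_j/\varphi_j$. This system has a moderate number of unknowns and equations. By Equation (\ref{eq:exact}), its kernel maps linearly onto the solution space of the input system.

We claim that multiplying its matrix by a vector has moderate cost. Let $T_j=Y_j+s\sum_{P\in\mathcal{S}}P$. Using Lemma \ref{lem:lift} a small number of times, we compute $v_j|_{T_j}$, and from it the local components. This gives $v_j|_{Y_j}$. Suppose $P\in\mathcal{S}$ has multiplicity $e$ in $Y_j$. When $v_j|_{Y_j}=0$, the first $s$ Taylor coefficients of $f_j$ at $P$ are the image of the local coefficients of $v_j$ of orders $e,\dots,e+s-1$ under a fixed $s\times s$ matrix. We use this linear rule for all $v_j$. Each input equation then takes $O(1)$ field operations, and the claim follows.

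The fixed data needed here are the local expansions of a small number of functions at the places of $\mathcal{T}$ and of the $Y_j$. We choose the polynomials $h_P$ of Notation \ref{not:main}(b) and the constants $c_i$ of Lemma \ref{lem:lift} once for all these places, and we store the expansions. This table has $O(n^{2+\delta})$ entries. Once $\mathcal{S}$ is given, the classes of these functions on $T_j$ are assembled by Chinese remaindering.

Finally, pad the matrix with zeros to make it square, and apply (W). If the result is not in the kernel, replace it by zero. A uniform vector of the kernel gives a uniform solution of the input system. So if non-zero solutions exist, we find one with probability at least $9/10-1/q\ge1/2$. The cost is that of a moderate number of computations of moderate cost.
\end{proof}

\begin{remark}
\label{rem:pre}
Suppose $X$ is given by a plane equation, and divisors by their places and multiplicities, the latter written in unary. Riemann--Roch spaces, principal divisors and local expansions can then be computed in expected polynomial time \cite{He}, and rational points are found by factoring the equation on random lines. The divisor $Z$ need not be computed. It suffices to choose the $\beta_i$ at random and to solve the linear condition $\varphi_jL(F_j)\subset V$ for $0\ne\varphi_j\in L(4B-F_j)$, repeating if necessary. Any solution satisfies Equation (\ref{eq:exact}). The further matrices used in \S\ref{s:decode} are obtained by linear algebra. So all tables can be built in expected polynomial time.
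\end{remark}

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:list}, and Corollary \ref{cor:good}}
\label{s:decode}

In this section $y=(y_1,\dots,y_N)$ is the received word, and $Q$ is a rational point outside $D$ and $G$.

The basic decoding algorithm \cite{SV} falls short of half the designed distance by $g/2$. Pellikaan \cite{Pe} observed that this loss disappears when the auxiliary divisor is in sufficiently general position. We achieve this by subtracting $g$ random points, which only adds $g$ equations.

\begin{proof}[Proof of Theorem $\ref{thm:unique}$]
Let $t=\lfloor(d^*-1)/2\rfloor$ and $F=(t+2g)Q$. Fix disjoint sets $\mathcal{T}_0$ and $\mathcal{T}_1$ of rational points outside $D$, $G$ and $Q$, with $\#\mathcal{T}_0=\deg(F+G)+1$ and $\#\mathcal{T}_1=20g^2$. Let $\mathcal{T}$ consist of these points and the $P_i$. Let $f\in L(G)$ give the nearest codeword, and let $E\le D$ be the divisor of errors, so that $\deg E\le t$. One round of the algorithm has three steps.

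\emph{Step 1.} Choose $g$ distinct points of $\mathcal{T}_1$ at random, and let $R$ be their sum. We claim that, with probability at least $17/19$,
\begin{equation}
\label{eq:general}
L(F+G-D+E-R)=0.
\end{equation}
The divisor $F+G-D+E$ has degree at most $2t+2g-d^*\le2g-1$. So its Riemann--Roch space has dimension at most $g$, and a non-zero element of it vanishes at fewer than $2g$ points of $\mathcal{T}_1$. Each successive point of $R$ is chosen from at least $19g^2$ points. As long as the remaining space is non-zero, this point fails to lower its dimension with probability at most $2/(19g)$. The claim follows.

\emph{Step 2.} Apply Theorem \ref{thm:solver} to the following system in $(u,v)\in L(F)\times L(F+G)$, including $\mathcal{T}_0$ in $\mathcal{S}$:
$$u|_R=v|_R=0,\qquad v(P_i)=y_i\,u(P_i)\quad(1\le i\le N).$$
Since $\deg(F-R-E)\ge g$, there is a non-zero $u_0\in L(F-R-E)$, and $(u_0,fu_0)$ is a non-zero solution. For any solution, $v-fu$ lies in $L(F+G-D+E-R)$. So if Equation (\ref{eq:general}) holds, every non-zero solution has $u\ne0$ and $v=fu$.

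\emph{Step 3.} Apply Theorem \ref{thm:solver} to the following system in $(f',c)\in L(G)\times L(0)$, including the $P_i$ in $\mathcal{S}$:
$$u(P)f'(P)=v(P)\,c\qquad(P\in\mathcal{T}_0).$$
Since $uf'-cv\in L(F+G)$, these equations say that $uf'=cv$. If Step 2 succeeded, the solutions are therefore the pairs $(cf,c)$. From a non-zero one we read off the codeword $(f'(P_i)/c)_i$.

We accept the result if $c\neq0$ and this codeword is within distance $t$ of $y$. An accepted result is correct because $2t<d^*$. Each round succeeds with probability at least $\frac{17}{19}\cdot\frac14>\frac15$, so the expected number of rounds is less than $5$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:list}$]
We follow Guruswami and Sudan \cite{GS}. We seek the codewords that agree with $y$ in at least $a=\lceil\sqrt{N\deg G}+\epsilon n\rceil$ places, and we may assume $a\le N$. Put
$$s=\lceil2/\epsilon\rceil,\qquad \ell=\lfloor sN/a\rfloor\le s/\epsilon,\qquad F=(sa-1)Q.$$
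We look for $\Phi(Z)=\sum_{j=0}^\ell f_jZ^j\neq0$, with $f_j\in L(F-jG)$, that has multiplicity at least $s$ at each $(P_i,y_i)$. These are $Ns(s+1)/2$ equations of the kind allowed in Theorem \ref{thm:solver}.

Since $a-N\deg G/a\ge a-\sqrt{N\deg G}\ge\epsilon n$, we have
$$sa-g-\frac{\ell\deg G}{2}\ \ge\ \frac{sa}{2}+\frac s2\Big(a-\frac{N\deg G}{a}\Big)-g\ \ge\ \frac{sa}2+N\ \ge\ \frac{(s+1)a}{2}.$$
By Riemann's inequality, the space of unknowns has dimension at least $\ell+1$ times the left side. As $\ell+1>sN/a$, this exceeds $Ns(s+1)/2$. So $\Phi$ exists. We include in $\mathcal{S}$ a fixed set of $sa$ further points. The values at these points determine the $f_j$. After at most two calls on average, we thus know a non-zero $\Phi$.

If $f\in L(G)$ agrees with $y$ in $a$ places, then $\Phi(f)\in L(F)$ has at least $sa$ zeros, so $\Phi(f)=0$. To find these roots, fix a rational point outside $F$ and $G$, with uniformizer $z$. Precomputed matrices with $O(n^2)$ entries turn the known values of the $f_j$ into their expansions modulo $z^{sa+\ell N}$. A non-zero $f_j$ has order less than $sa$ at this point.

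Now apply the recursion of Roth and Ruckenstein \cite{RR}. It divides $\Phi$ by the largest possible power of $z$, finds the roots $\alpha$ of the result modulo $z$, and continues with $\Phi(\alpha+zZ)$. There are at most $\ell$ branches at each depth, and each step after the first loses at most $\ell$ terms of precision. After $N$ steps we have at most $\ell$ series modulo $z^N$, which include the expansions of all roots of $\Phi$ in $L(G)$. This takes $O(n^2)$ field operations and $O(n)$ root findings in degree at most $\ell$.

Since $N>\deg G$, an element of $L(G)$ is determined by its expansion modulo $z^N$. One more precomputed matrix therefore turns each candidate into a codeword, and we keep those that are close enough to $y$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:good}$]
Take curves with $g\to\infty$ and $\#X(k)/g\to A(q)$, and let $D$ be the sum of all rational points. A curve over a finite field has divisors of every degree, and by weak approximation they can be moved away from $D$. Choose $G$ of degree $\lceil RN\rceil+g-1$. Then $n=O(N)$, the rate is at least $R$, and Theorem \ref{thm:unique} applies.
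\end{proof}

\section{An application to erasures and interpolation}
\label{s:erasure}

We now prove Theorem \ref{thm:erasure}. In this section implied constants may depend on $p$, and all divisors are moderate.

The functions in Lemma \ref{lem:lift} have far more poles than Riemann--Roch requires. We remove these poles with the Cartier operator. Using this operator to produce sections of adjoint bundles is a standard idea in positive characteristic; see \cite{Sc}. For a power $\rho=p^e$, let $\mathcal{C}_\rho$ be the $e$-th iterate of the Cartier operator. It maps $\Omega_X(\rho A)$ to $\Omega_X(A)$ for every divisor $A$. For a separating function $z$, any function $u$, and $a_i\in k$, it satisfies
\begin{equation}
\label{eq:cartier}
\mathcal{C}_\rho\Big(u^\rho\sum_ia_iz^i\,\frac{dz}z\Big)=u\sum_ja_{\rho j}^{1/\rho}z^j\,\frac{dz}z.
\end{equation}

A semilinear map between coordinate spaces is an automorphism of $k$, applied to each coordinate, followed by a matrix. We call it \emph{fast} if the matrix is computed by a linear circuit of moderate size. Applying an automorphism of $k$ to the constants of a circuit does not change its size, so sizes add under composition. The transpose of a fast matrix is fast \cite[Thm. 13.20]{BCS}. A map into $\HH^0(X,\mathcal{L})$ is called fast if its composite with the restriction to each moderate effective divisor is fast.

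\begin{lemma}
\label{lem:umans}
The map in Lemma $\ref{lem:comp}$ and the map $w$ in Lemma $\ref{lem:lift}$ are fast.
\end{lemma}

\begin{proof}
We only have to replace (KU) by a linear circuit. This is Umans's algorithm \cite{Um}, which we recall. Let $\rho$ be the least power of $p$ greater than $\nu^2m+1$, so that $\rho^\nu$ is moderate. After an extension of logarithmic degree, $k$ contains a generator $\gamma$ of $\mathbb{F}_\rho^*$. Let $S=k[u]/(u^{\rho-1}-\gamma)$.

For a point $\alpha=(\alpha_0,\dots,\alpha_{\nu-1})\in k^\nu$, choose $\psi\in k[u]$ of degree less than $\nu$ with $\psi(\gamma^i)^{\rho^i}=\alpha_i$. In $S$ we have $u^{\rho^i}=\gamma^iu$. So $\psi^{\rho^i}$ is represented by a polynomial of degree less than $\nu$ whose value at $u=1$ is $\alpha_i$. For $\phi\in\mathcal{P}_m$, put $\phi^*(v)=\phi(v,v^\rho,\dots,v^{\rho^{\nu-1}})$. Then $\phi^*(\psi)\in S$ is represented by a polynomial of degree less than $\nu^2m<\rho-1$ whose value at $1$ is $\phi(\alpha)$. It therefore suffices to evaluate the one-variable polynomial $\phi^*$, of moderate degree, at a moderate number of fixed elements of $S$. A remainder tree does this by a linear circuit of moderate size.
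\end{proof}

\begin{lemma}
\label{lem:local}
Let $T,T'$ be effective divisors, let $A$ be a divisor, and let $\rho$ be a small power of $p$.
\begin{itemize}
\item[(i)] Every change of coordinates on $\mathcal{L}|_T$ is fast.
\item[(ii)] Every $\OO_X$-linear map $\mathcal{L}|_T\to\mathcal{L}'|_{T'}$ is fast. If it is injective, it has a fast linear left inverse.
\item[(iii)] The map $\mathcal{C}_\rho:\Omega_X(\rho A)|_{\rho T}\to\Omega_X(A)|_T$ is fast and has a fast right inverse.
\item[(iv)] The matrix of the residue pairing $\OO_X(-A)|_T\times\Omega_X(A+T)|_T\to k$ is invertible, and both it and its inverse are fast.
\end{itemize}
\end{lemma}

\begin{proof}
A change of coordinates is a substitution $a(z)\mapsto a(\xi)$ followed by multiplication by a fixed unit. The substitution is the case $\xi_i=\xi^{m^{i-1}}$ of Lemma \ref{lem:comp}. This proves (i), and from now on we may choose coordinates freely.

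For (ii), use a generator $z$ of $\OO_{T+T'}$. The map becomes a $k[z]$-linear map $k[z]/(h)\to k[z]/(h')$. It is the composite of reduction modulo some $h''$, multiplication by a unit, and multiplication by $h'/h''$. It is injective only if $h''=h$, and then polynomial division gives a left inverse.

For (iii) and (iv), let $z$ be a function, regular along $T$, that generates $\OO_{2\rho T}$. Let $h$ be its minimal polynomial in $\OO_T$. Then $\OO_{\rho T}=k[z]/(h^\rho)$, and $dz$ generates $\Omega_X$ along $T$. Trivialize $\OO_X(A)$ by a local equation along $T$. By Equation (\ref{eq:cartier}), the matrix in (iii) just selects every $\rho$-th coordinate. The pairing in (iv) sends $(a,\,a'dz/h)$ to the coefficient of $z^{\deg h-1}$ in $aa'\bmod h$. After its columns are reversed, its matrix is triangular Toeplitz with diagonal entries $1$. So this matrix and its inverse are multiplications by truncated power series.
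\end{proof}

Let $A$ be a divisor of positive degree and let $Y$ be an effective divisor. Since $\HH^1(X,\Omega_X(A))=0$, the restriction map
\begin{equation}
\label{eq:res}
\HH^0(X,\Omega_X(A+Y))\longrightarrow\Omega_X(A+Y)|_Y
\end{equation}
is surjective. Call the pair $(A,Y)$ \emph{good} if this map has a fast linear right inverse.

\begin{lemma}
\label{lem:slack}
If $\deg A\ge n$, then $(A,Y)$ is good.
\end{lemma}

\begin{proof}
Let $B$ and $w$ be attached to $Y$ by Lemma \ref{lem:lift}. Let $\rho$ be the least power of $p$ with $\rho n>\deg B$; it is small. Put $\mathcal{M}_j=\Omega_X(\rho A+jY)$. For $1\le j\le\rho$ we have $\HH^1(X,\mathcal{M}_{j-1}(-B))=0$. So some section $\beta_j$ of $\mathcal{M}_j(-B)$ generates this sheaf along $Y$. Since $B$ is disjoint from $Y$, the formula $\sigma_j(a)=\beta_j\,w(a/\beta_j)$ defines a fast right inverse of $\HH^0(X,\mathcal{M}_j)\to\mathcal{M}_j/\mathcal{M}_{j-1}$.

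Given $\alpha_\rho\in\mathcal{M}_\rho/\mathcal{M}_0$, define for $j=\rho,\dots,1$
$$\eta_j=\sigma_j(\alpha_j\bmod\mathcal{M}_{j-1}),\qquad \alpha_{j-1}=\alpha_j-\eta_j\in\mathcal{M}_{j-1}/\mathcal{M}_0.$$
Then $\tau(\alpha_\rho)=\sum_j\eta_j$ defines a right inverse of $\HH^0(X,\mathcal{M}_\rho)\to\mathcal{M}_\rho|_{\rho Y}$. It is fast, since it consists of a small number of steps whose sizes have a common moderate bound.

Let $\iota$ be a fast right inverse of $\mathcal{C}_\rho:\mathcal{M}_\rho|_{\rho Y}\to\Omega_X(A+Y)|_Y$. Then $\mathcal{C}_\rho\circ\tau\circ\iota$ is a right inverse of (\ref{eq:res}). It is linear because the two field automorphisms cancel. To compute its restriction to $T$, we compute the restriction of $\tau\circ\iota$ to $\rho T$ and apply Lemma \ref{lem:local}(iii).
\end{proof}

\begin{lemma}
\label{lem:dual}
Let $G$ be a divisor, and let $I$ and $Y$ be effective divisors. In each of the following cases there is a fast linear map $\OO_X(G)|_I\to\OO_X(G)|_Y$ that takes $f|_I$ to $f|_Y$ for all $f\in L(G)$:
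\begin{itemize}
\item[(i)] $I$ and $Y$ are disjoint, and $(I-G,Y)$ is good;
\item[(ii)] $\deg I\ge\deg G+n$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), let $\sigma$ be a fast right inverse for $(I-G,Y)$. For $f\in L(G)$ and $\alpha\in\Omega_X(I+Y-G)|_Y$, the form $f\sigma(\alpha)$ has poles only on $I+Y$. The residue theorem gives
$$\langle f|_Y,\alpha\rangle=-\langle f|_I,\sigma(\alpha)|_I\rangle.$$
So the required map is minus the transpose of $\alpha\mapsto\sigma(\alpha)|_I$ with respect to the residue pairings. It is fast by Lemma \ref{lem:local}(iv).

In case (ii), choose an effective divisor $I'$ of degree $\deg I$ that is disjoint from $I$ and $Y$. By Lemma \ref{lem:slack}, case (i) takes us from $I$ to $I'$ and then from $I'$ to $Y$.
\end{proof}

To reach $\deg A=1$, we need about $\log_pn$ more applications of the Cartier operator. Performed at once, they would multiply the required precision by $n$. We perform them one at a time and use Lemma \ref{lem:dual}(ii) to restore the precision after each.

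\begin{proposition}
\label{prop:good}
If $\deg A\ge1$ and $Y$ is a sum of distinct rational points, then $(A,Y)$ is good.
\end{proposition}

\begin{proof}
Let $e\ge0$ be minimal with $p^e\deg A\ge n$, and put $\mathcal{L}_i=\Omega_X(p^iA+Y)$ for $0\le i\le e$. These sheaves have moderate degree. Since $\mathcal{L}_{i+1}\subset\Omega_X(p(p^iA+Y))$, the operator $\mathcal{C}_p$ maps $\mathcal{L}_{i+1}$ to $\mathcal{L}_i$. It also maps $\mathcal{L}_{i+1}(-Y)$ to $\mathcal{L}_i(-Y)$.

At a point of $Y$, let $z$ be a uniformizer and let $u$ be a local equation of $A$. Then $u^{-p^i}dz/z$ generates $\mathcal{L}_i$ there. By Equation (\ref{eq:cartier}), the induced map $\mathcal{L}_{i+1}|_Y\to\mathcal{L}_i|_Y$ takes the $p$-th root of each coordinate in these bases. Passing between these bases and the coordinates of Notation \ref{not:main}(b) is multipoint evaluation or interpolation. So the composite $\theta:\mathcal{L}_e|_Y\to\mathcal{L}_0|_Y$ is bijective and has a fast inverse. Lemma \ref{lem:slack} provides a fast right inverse $\sigma_e$ for $(p^eA,Y)$. Then
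$$\sigma=\mathcal{C}_{p^e}\circ\sigma_e\circ\theta^{-1}$$
is a linear right inverse of (\ref{eq:res}).

To see that $\sigma$ is fast, fix a moderate effective divisor $I$ with $\deg I\ge n+\deg\mathcal{L}_i$ for all $i$. Put $\eta_e=\sigma_e(\theta^{-1}\alpha)$ and $\eta_i=\mathcal{C}_p(\eta_{i+1})$. We first compute $\eta_e|_I$. From $\eta_{i+1}|_I$ we obtain $\eta_{i+1}|_{pI}$ by Lemma \ref{lem:dual}(ii), and then $\eta_i|_I$ by Lemma \ref{lem:local}(ii) and (iii). There are $O(\log n)$ steps, and their sizes have a common moderate bound. A last application of Lemma \ref{lem:dual}(ii) gives the restriction of $\eta_0=\sigma(\alpha)$ to any moderate effective divisor.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:erasure}$]
In part (i), the pair $(I-G,Y)$ is good by Proposition \ref{prop:good}, and Lemma \ref{lem:dual}(i) applies. In part (ii), write $\OO_X(G)\cong\Omega_X(A+Y)$. Then $\deg A=\deg(G-Y)-(2g-2)\ge1$, and Proposition \ref{prop:good} gives $\sigma$. Taking $\nu$ large in terms of $\delta$ completes the proof.
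\end{proof}

\end{document}
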